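# Correlators of finite logarithmic conformal field theories: existence on all world sheets, and classification

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fuchs, Schweigert and Yang constructed the correlators of rational conformal field theory from string-nets and asked for an extension beyond semisimplicity. We give one. For every modular category we construct a consistent system of correlators on all oriented world sheets, with arbitrary boundary conditions and defect networks, whose phases are arbitrary pivotal module categories. No separability is assumed. We also prove that a simple commutative symmetric Frobenius algebra in a modular category is modular invariant if and only if it is Lagrangian. Together with a theorem of Shimizu and Yadav, this shows that the construction realizes every simple bulk algebra.

## 1. Introduction

The ground field $k$ is algebraically closed of characteristic zero. A *modular category* is a finite ribbon category with trivial Müger centre. It need not be semisimple.

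The chiral data of a finite rigid conformal field theory form a modular category $\mathcal C$. Solving the theory means finding a *consistent system of correlators*. This is a vector, for each world sheet, in the space of conformal blocks of $Z(\mathcal C)\simeq\mathcal C^{\rm rev}\boxtimes\mathcal C$, invariant under mapping classes and compatible with sewing.

For semisimple $\mathcal C$, such systems were constructed in [FRS] and, by string-nets, in [FSY]. The bulk theories with a unique vacuum were classified in [KR]. The non-semisimple (logarithmic) case is the long-term goal stated in [FSY].

### Previous results beyond semisimplicity

- Fuchs and Schweigert showed that consistent systems of bulk correlators correspond to *modular Frobenius algebras* [FS1]. Examples coming from Hopf algebras were found in [FSSt].
- They proposed that every indecomposable *pivotal module category* defines a full theory, whose fields are internal natural transformations [FS3]. They checked genus-zero consistency conditions.
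- Woike [Wo] constructed open-closed correlators from any *special* symmetric Frobenius algebra in $\mathcal C$, with one boundary condition and no defects. He showed that these are all the systems satisfying an additional bulk–boundary compatibility.
- Hofer and Runkel [HR] constructed correlators with defects, assuming a three-dimensional defect TFT with certain properties. They verified the assumptions in the Cardy case.
- Open correlators from pivotal module categories appear in [BW]. Non-rigid theories, with fewer sewing operations, are treated in [MW].
- Shimizu and Yadav [SY2] classified Lagrangian algebras in $Z(\mathcal C)$ by exact module categories.

### New results

**Theorem A** (stated precisely in §2.4). *Let $\mathcal C$ be modular. There is a consistent system of correlators on all oriented open-closed world sheets, in which phases are arbitrary pivotal module categories, defect lines are arbitrary module functors, and boundary conditions are arbitrary objects. Its fields and operator products are those proposed in* [FS3].

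**Theorem B.** *A simple commutative symmetric Frobenius algebra in a modular category is modular if and only if it is Lagrangian.*

Here *simple* means nonzero and without nonzero proper ideals.

**Corollary C.** *Let $\mathcal C$ be modular. The map $\mathcal M\mapsto\underline{\mathrm{Nat}}(\mathrm{id}_{\mathcal M},\mathrm{id}_{\mathcal M})$ is a bijection from equivalence classes of indecomposable pivotal module categories to algebra-isomorphism classes of simple modular Frobenius algebras in $Z(\mathcal C)$. Hence every simple bulk algebra belongs to one of the theories of Theorem A.*

Section 7 gives two further results. Every non-semisimple factorizable ribbon Hopf algebra has a theory that comes from no special Frobenius algebra. Also, "simple" cannot be weakened to "unique vacuum", so the literal analogue of the Kong–Runkel theorem is false.

As in [FSY, Wo, HR], conformal blocks are those of the topological modular functor. We do not address their comparison with the analytic blocks of a vertex algebra.

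### Method

In [FSY] a correlator is a string-net built from graphs labelled by a special Frobenius algebra. We instead define a correlator as a *function on string-nets*. We superimpose a test string-net on the defect network and evaluate the result by a two-dimensional state sum. A projective object of $\mathcal C$ acts on a module category by a retract of a functor factoring through vector spaces. So it opens a slit in the surface, and the slit makes separability unnecessary.

The state sum adapts the open field theory of a Calabi–Yau category [Co]. Its semisimple relatives are in [DKR, HLS, KH]. The use of projective labels comes from [CGP, MSWY]. The operator $Q$ in §6 is an unnormalized form of the projector onto local modules in [KO].

## 2. Setting

In §§2–5, $\mathcal C$ may be any pivotal finite tensor category. We use the terminology of [EGNO].

### 2.1 Traced module categories

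A *Calabi–Yau category* is a finite linear abelian category with linear forms $t_q:\mathrm{End}(q)\to k$ for all projective $q$. We require that $t_q(fg)=t_{q'}(gf)$, and that this pairing of $\mathrm{Hom}(q',q)$ with $\mathrm{Hom}(q,q')$ is nondegenerate.

A *traced module category* is an exact left $\mathcal C$-module category with a Calabi–Yau structure such that
$$t_{X\triangleright q}(f)=t_q(\mathrm{ptr}_Xf)\qquad(X\in\mathcal C).\tag{1}$$
Here $\mathrm{ptr}_X$ is the left partial trace.

For modular $\mathcal C$, an exact module category admits such a trace if and only if it is pivotal, meaning that its relative Serre functor is isomorphic to the identity as a module functor. This follows from three known facts:

- Traces correspond to module isomorphisms from the identity to the Nakayama functor [SS].
- Modular categories are unimodular and ribbon, hence spherical [SS].
- For spherical $\mathcal C$, the Nakayama and relative Serre functors are isomorphic as module functors [FSS, Thm. 4.26].

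Lemma 3.1 shows that traced module categories, module functors and module transformations form a pivotal 2-category $\mathfrak M$. Internal Homs and internal natural transformations [FS2] are defined by
$$\mathrm{Hom}_{\mathcal C}(X,\underline{\mathrm{Hom}}(m,n))=\mathrm{Hom}(X\triangleright m,n),\qquad 
\mathrm{Hom}_{Z(\mathcal C)}(X,\underline{\mathrm{Nat}}(G,G'))=\mathrm{Nat}_{\mathcal C}(X\triangleright G,G').$$

### 2.2 Diagrams and world sheets

Let $\mathfrak K$ be a pivotal 2-category of linear categories, functors and natural transformations. Write $G^*$ for the two-sided adjoint of $G$.

A *$\mathfrak K$-diagram* on a compact oriented surface is a finite embedded graph with oriented edges and the following labels.

- Regions carry objects of $\mathfrak K$, and edges carry 1-morphisms. A transverse path *reads* a composite $G=G_1\cdots G_r$, which maps the category at its end to the category at its start. Edges crossed negatively contribute their adjoints.
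- An interior vertex carries a 2-morphism $\mathrm{id}\Rightarrow G$, where $G$ is read around the vertex.
- A boundary segment carries an arbitrary object of the adjacent category.
- A boundary vertex between segments labelled $m,n$ carries a morphism $m\to Gn$, where $G$ is read around the vertex.

A transverse circle or properly embedded arc $z$ inherits a *boundary datum*, namely $G$ or $(m,G,n)$. Put
$$V(z)=\mathrm{Hom}_{\mathfrak K}(\mathrm{id},G)\qquad\text{or}\qquad V(z)=\mathrm{Hom}(m,Gn).$$
By pivotality, the first space does not depend on the starting point.

A diagram on a disc bounded by $z$ evaluates to a vector in $V(z)$ by the graphical calculus [FSY2]. So does a diagram on a half-disc bounded by $z$ and a labelled boundary arc. There one treats objects as functors from $\mathrm{vect}$, whose lines are never bent. A *local relation* is a linear combination of diagrams that agree outside a disc or half-disc and whose evaluations inside it sum to zero.

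A *world sheet* $\mathcal S$ is an $\mathfrak M$-diagram on an open-closed bordism $\Sigma:Y\to Y'$. Only the free boundary is labelled, and edges may end transversally on the gluing boundary $Y\sqcup Y'$. The *field* of a gluing circle or gluing interval is
$$\mathbb F(G)=\underline{\mathrm{Nat}}(\mathrm{id},G)\in Z(\mathcal C),\qquad \mathbb F(m,G,n)=\underline{\mathrm{Hom}}(m,Gn)\in\mathcal C.\tag{2}$$
The world sheets and fields of [FSY] are the case where $\mathcal C$ is semisimple and the phases are categories of modules over simple special symmetric Frobenius algebras.

### 2.3 Conformal blocks

We use the string-net modular functor of [MSWY].

A *marking* $a$ of $Y$ is a finite set of oriented interior points labelled by projective objects, with at least one point on each component. The space $\mathrm{sn}(\Sigma;a,a')$ is spanned by $\mathcal C$-labelled graphs with projective edge labels and boundary values $a,a'$. The graphs avoid the free boundary and have an edge in each component of $\Sigma$. One divides by isotopy and by the relations of the graphical calculus in discs whose boundary meets the graph.

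Markings and string-nets on $Y\times[0,1]$ form a category $\mathcal A(Y)$. We use the following results of [MSWY].

1. These data form an open-closed modular functor. In particular, if $\cup\Sigma$ is obtained by sewing an outgoing component to an incoming one, then
$$\mathrm{sn}(\cup\Sigma;a,a')=\int^b\mathrm{sn}(\Sigma;a\sqcup b,a'\sqcup b).\tag{3}$$
2. Finite-dimensional modules over $\mathcal A([0,1])$ and $\mathcal A(S^1)$ form $\mathcal C$ and $Z(\mathcal C)$. An object $E$ corresponds to $E(a)=\mathrm{Hom}_{\mathcal C}(P,E)$, where $P$ is the tensor product of the labels of $a$, dualized according to orientation. Strands winding around the cylinder act by the half-braiding.
3. The closed part is Lyubashenko's modular functor for $Z(\mathcal C)$.

Let $E,E'$ be modules over $\mathcal A(Y),\mathcal A(Y')$. The space of conformal blocks is
$$\mathrm{Bl}(\Sigma;E,E')=\mathrm{Hom}\big(\mathrm{sn}(\Sigma)\otimes_{\mathcal A(Y)}E,\;E'\big).$$
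Thus a block $\varphi$ assigns to each $\Gamma\in\mathrm{sn}(\Sigma;a,a')$ a linear map $\varphi(\Gamma):E(a)\to E'(a')$, linearly in $\Gamma$ and naturally in $a,a'$. Mapping classes act through their action on graphs.

For modular $\mathcal C$ and connected $\Sigma$ of genus $g$ without free boundary, this is the usual space $\mathrm{Hom}_{Z(\mathcal C)}(\bigotimes E_i,\bigotimes E_j'\otimes K^{\otimes g})$, where $K$ is the coend of $Z(\mathcal C)$.

The sewing map along components labelled $E_0$ is the partial trace
$$s(\varphi)(\cup\Gamma)=\mathrm{tr}_{E_0(b)}\,\varphi(\Gamma),\qquad\Gamma\in\mathrm{sn}(\Sigma;a\sqcup b,a'\sqcup b).\tag{4}$$
It is well defined by (3). It is the usual structure map of the left exact coend, because the trace identifies $\int^{E_0}\mathrm{Hom}_k(E_0(b),E_0(b'))$ with $\mathcal A(b',b)^*$.

### 2.4 The existence theorem

**Theorem A.** *Let $\mathcal C$ be a pivotal finite tensor category. There are vectors*
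$$\mathrm{Cor}(\mathcal S)\in\mathrm{Bl}(\Sigma;\mathbb F_{\rm in},\mathbb F_{\rm out}),$$
*one for each world sheet, with fields* (2)*, having the following properties.*

1. *$\mathrm{Cor}$ commutes with isomorphisms of world sheets and is invariant under isotopy. In particular, $\mathrm{Cor}(\mathcal S)$ is invariant under the mapping class group of $\mathcal S$.*
2. *$\mathrm{Cor}$ takes disjoint unions to tensor products, and $s(\mathrm{Cor}(\mathcal S))=\mathrm{Cor}(\cup\mathcal S)$ for every sewing along circles or intervals.*
3. *The product cylinder or strip over a boundary datum has the identity as its correlator. Hence all two-point functions are nondegenerate.*
4. *$\mathrm{Cor}$ vanishes on local relations between world sheets.*
5. *The operator products are the vertical and horizontal compositions of internal natural transformations, the composition of internal Homs, and the canonical maps $\underline{\mathrm{Nat}}(G,G')\to\underline{\mathrm{Hom}}(Gm,G'm)$.*

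## 3. A pivotal 2-category

Let $q$ be projective in a Calabi–Yau category. The map $\mathrm{Hom}(q,m)\to\mathrm{Hom}(m,q)^*$ is an isomorphism for all $m$, because both sides are right exact in $m$. So projectives are injective. By counting indecomposables, injectives are projective.

Let $\mathfrak B$ be the 2-category of Calabi–Yau categories, exact functors preserving projectives, and all natural transformations. It contains $\mathrm{vect}$ with the ordinary trace. Part (a) below is well known; compare [Br].

**Lemma 3.1.**

(a) *$\mathfrak B$ is pivotal, and the induced duality on $\mathrm{End}_{\mathfrak B}(\mathrm{vect})=\mathrm{vect}$ is the usual one.*

(b) *For traced $\mathcal M$, the action $\mathcal C\to\mathrm{End}_{\mathfrak B}(\mathcal M)$ is pivotal.*

(c) *A module functor between traced module categories is a 1-morphism of $\mathfrak B$, and its two units and two counits are module transformations.*

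*Proof.* (a) Let $G^*$ be the right adjoint of $G$, with unit $u:\mathrm{id}\Rightarrow G^*G$. It is exact because $G$ preserves projectives, and it preserves injectives because $G$ is exact. So it lies in $\mathfrak B$. For projective $q$,
$$\mathrm{Hom}(G^*r,q)\cong\mathrm{Hom}(q,G^*r)^*\cong\mathrm{Hom}(Gq,r)^*\cong\mathrm{Hom}(r,Gq).$$
By left exactness, this extends to all $q$ and makes $G^*$ left adjoint to $G$. Each step is natural in $G$ and compatible with composition, so we obtain a pivotal structure.

The new counit $e:G^*G\Rightarrow\mathrm{id}$ is characterized by
$$t_{Gq}(f)=t_q\big(e_q\circ G^*(f)\circ u_q\big)\qquad\text{for all }f\in\mathrm{End}(Gq).\tag{5}$$
For an endofunctor $W\otimes-$ of $\mathrm{vect}$, this forces $e$ to be the ordinary evaluation.

(b) For $G=X\triangleright-$, comparing (1) with (5) gives $e=\mathrm{ev}_X\triangleright-$.

(c) A module functor $G$ between exact module categories is exact [EGNO, §7.6]. Every projective $q$ is a summand of $P\triangleright q$ for some projective $P\in\mathcal C$, and $G(P\triangleright q)\cong P\triangleright Gq$ is projective. So $G$ lies in $\mathfrak B$.

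Give $G^*$ the module structure for which $G\dashv G^*$ is a module adjunction. Suppress the module constraints and let $f\in\mathrm{End}(X\triangleright Gq)$. By (1), (5) and (1) again,
$$t_{X\triangleright q}\big((X\triangleright e_q)\,G^*(f)\,u_{X\triangleright q}\big)=t_q\big(e_q\,G^*(\mathrm{ptr}_Xf)\,u_q\big)=t_{Gq}(\mathrm{ptr}_Xf)=t_{G(X\triangleright q)}(f).$$
Thus $e_{X\triangleright q}=X\triangleright e_q$ by (5). Transformations of exact functors are determined on projectives, so $e$ is a module transformation. The triangle identities give the same for its unit. ∎

**Lemma 3.2.** *If $\mathcal M$ is traced and $P\in\mathcal C$ is projective, then $P\triangleright-$ is a retract of a composite $\mathcal M\to\mathrm{vect}\to\mathcal M$ in $\mathfrak B$.*

*Proof.* Write $\mathcal M=B\text{-mod}$ and $P\triangleright-=L\otimes_B-$. The functor is exact, so $L$ is projective as a right module. A projective bimodule resolution of $L$ therefore stays exact under $-\otimes_Bm$. This gives
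$$\mathrm{Ext}^1_{B\otimes B^{\rm op}}(L,\mathrm{Hom}_k(m,n))\cong\mathrm{Ext}^1_B(P\triangleright m,n)=0,$$
since $P\triangleright m$ is projective. Every simple bimodule has the form $\mathrm{Hom}_k(m,n)$, so $L$ is a summand of $B^r\otimes_kB$ for some $r$. This bimodule represents the forgetful functor followed by $B^r\otimes_k-$. ∎

## 4. A state sum without separability

In this section diagrams are $\mathfrak B$-diagrams and there is no gluing boundary.

A *gap* is a point of a region labelled $\mathrm{vect}$. An *anchor* is either a gap or a point on an edge whose label is a retract of a composite through $\mathrm{vect}$. A diagram or boundary datum is *admissible* if each component of its underlying manifold contains an anchor. A local relation in $D$ is *admissible* if each component contains an anchor outside $D$.

A vector $v\in V(z)$ defines a *cap*: a disc or half-disc with the single vertex $v$. Write $\bar z$ for $z$ with reversed orientation.

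**Proposition 4.1.** *There are scalars $\langle\Sigma\rangle$, defined for all admissible diagrams $\Sigma$, with the following properties.*

(a) *They are invariant under orientation-preserving diffeomorphisms, are multiplicative under disjoint union, and satisfy all admissible local relations.*

(b) *Let $z$ be a connected admissible boundary datum. The pairing $\beta_z:V(z)\times V(\bar z)\to k$, obtained by evaluating two caps glued along $z$, is nondegenerate. If $z$ occurs as a transverse circle or arc in $\Sigma$, then*
$$\langle\Sigma\rangle=\sum_i\langle\Sigma_z(v_i,v^i)\rangle.\tag{6}$$
*Here $v_i,v^i$ are dual bases, and $\Sigma_z(v,w)$ is $\Sigma$ cut along $z$ and closed with the caps $v,w$.*

*Proof.* We define $\langle\Sigma\rangle$ for connected $\Sigma$ and extend multiplicatively.

**Step 1: closed surfaces with a gap.** Choose a cell decomposition whose 0-cells are gaps and whose 1-cells are transverse to the graph.

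An oriented 1-cell $\ell$ reads an endofunctor of $\mathrm{vect}$, that is, a vector space $W_\ell$. The reversed cell reads $W_\ell^*$. A face with sides $\ell_1,\dots,\ell_r$ evaluates to a tensor in $W_{\ell_1}\otimes\dots\otimes W_{\ell_r}$. By Lemma 3.1(a), changing the initial corner only permutes the factors. Define $\langle\Sigma\rangle$ by contracting all face tensors along the 1-cells.

The following moves preserve this number.

- *Isotopy of a 1-cell.* The thin strip between two successive positions evaluates to a linear map. It can be absorbed into the face on either side.
- *Dividing a face by a new 1-cell.* The old face tensor is the contraction of the two new ones.
- *Adding a gap inside a face as a new 0-cell, joined to a corner by a 1-cell $\ell$.* The face tensor acquires adjacent factors $W_\ell\otimes W_\ell^*$. By Lemma 3.1(a), contracting them is the counit that closes the slit along $\ell$. This returns the old tensor.

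The third move lets us give any two decompositions the same 0-cells, at least three in number. The second move and its inverse turn each decomposition into an ideal triangulation, and they realize flips. Any two ideal triangulations with the same vertices are related by flips and isotopy [Ha]. So $\langle\Sigma\rangle$ is well defined, and hence diffeomorphism invariant.

If there is a gap outside a disc $D$, choose the decomposition with $D$ inside one face. This proves the local relations in $D$.

**Step 2: surfaces with boundary and a gap.** We induct on the number of boundary circles.

A *tether* is an embedded transverse arc $\gamma$ from a gap $x$ to a segment of a boundary circle $b$. If $\gamma$ reads $G$ and ends at the label $m$, then $U=Gm$ is a vector space. Choose an annulus $A\supset\gamma$ bounded by $b$ and a transverse circle $z$ that meets $\gamma$ only at $x$. Read from $x$, the circle gives a vector space $W=V(z)$.

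Cutting $A$ along $\gamma$ gives a half-disc, which evaluates to a linear map $U\to W\otimes U$. Let $w\in W$ be its trace over $U$. Replace $A$ by the cap $w$, call the result $\Sigma_\gamma$, and put
$$\langle\Sigma\rangle=\langle\Sigma_\gamma\rangle.$$
Enlarging $A$ applies a linear map to $W$, and this commutes with the trace over $U$. So the choice of $A$ affects $\Sigma_\gamma$ only by a local relation.

We check independence of the tether. First let $\gamma,\gamma'$ be disjoint.

- If they end on different circles, the two replacements commute, and the values agree by induction.
- If they end on the same circle, choose one annulus for both, with $z$ passing through both gaps. Its two half-discs give maps $U\to W_1\otimes U'$ and $U'\to W_2\otimes U$. Both versions of $w$ are the contraction of these maps over $U$ and $U'$.

In general, we may assume that $\gamma,\gamma'$ have distinct endpoints and cross transversally $r>0$ times. Follow a parallel copy of $\gamma'$ from its gap until it first reaches $\gamma$, then follow a parallel copy of $\gamma$ to the boundary. With the appropriate choice of sides, this tether is disjoint from $\gamma$ and crosses $\gamma'$ fewer than $r$ times. Induction on $r$ proves independence.

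Given a local relation in $D$ with a gap outside $D$, choose a tether avoiding $D$. If $D$ is a half-disc on $b$, choose $A\supset D$. Otherwise choose $A$ disjoint from $D$ and use induction. In both cases the relation holds.

**Step 3: general anchors.** At an anchor on an edge, insert the inclusion and retraction that factor its label through $\mathrm{vect}$. This creates a small bigon containing a gap. Define $\langle\Sigma\rangle$ to be the value of the new diagram.

Once a gap exists, a further insertion is a local relation with a gap outside it. Performing two insertions therefore shows that the value is independent of choices and agrees with Steps 1 and 2. For an admissible local relation, make the insertion outside its disc or half-disc. This proves (a).

**Step 4: cutting.** We first treat two basic cases.

*Case 1: $z$ is a circle through a gap.* Then $V(z)=W$ and $V(\bar z)=W^*$, and Step 1 shows that $\beta_z$ is the ordinary pairing. Remove the boundary of $\Sigma$ using tethers that avoid $z$. This is possible because there are gaps on both sides of $z$. Now choose a decomposition with $z$ as a 1-cell. The cut surface inherits a decomposition with two additional faces, whose tensors are $v_i$ and $v^i$. Summing over $i$ restores the contraction along $z$, which is (6).

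*Case 2: $z$ is an arc inside a region labelled $\mathrm{vect}$, with both ends labelled $k$.* Then $V(z)=k$ and $\beta_z(1,1)=1$. We must show that cutting does not change the value. Use short tethers near the ends of $z$, so that $U=k$.

If $z$ joins two different circles, removing them produces vertices $w,w'$. Removing the merged circle of the cut surface produces $w\otimes w'$. The two results differ by a local relation.

If $z$ joins a circle to itself, removing that circle produces a vertex $w\otimes w'$. Split it into two vertices. Then $z$ closes up to a circle that passes between them and lies in a region labelled $\mathrm{vect}$. By Case 1, we may cut along this circle without changing the value. The result is the original cut surface with its two new boundary circles removed.

*Reduction to the basic cases.* Suppose that local relations away from the ends turn $z\times[0,1]$ into a sum of diagrams whose middle slices $z_j$ satisfy (b). The two halves of these diagrams define maps
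$$i_j:V(z)\to V(z_j),\qquad r_j:V(z_j)\to V(z),\qquad \sum_jr_ji_j=\mathrm{id}.$$
Read in the opposite direction, they define the adjoint maps with respect to $\beta$. If $v$ is in the radical of $\beta_z$, then each $i_jv$ is in the radical of $\beta_{z_j}$, so $v=0$. The same argument applies to $\bar z$, so $\beta_z$ is nondegenerate.

Cutting along the $z_j$ gives (6) with some tensor in $V(z)\otimes V(\bar z)$ that does not depend on $\Sigma$. Applying this formula to two caps glued along $z$ shows that the tensor is the copairing of $\beta_z$. So $z$ satisfies (b).

We apply this reduction three times.

1. The insertion of Step 3 reduces any admissible $z$ to one passing through a gap. This finishes the case of circles.
2. For an arc through a gap, absorb the edges on each side of the gap into the boundary label, using two boundary vertices labelled $\mathrm{id}_{Gm}$. The middle slice now lies in a region labelled $\mathrm{vect}$.
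3. Its ends are labelled by vector spaces. Writing their identities as sums of maps through $k$ reduces to Case 2. ∎

## 5. Proof of Theorem A

### Superposition

Let $\mathcal S$ be a world sheet, and let $\Gamma$ be a graph representing an element of $\mathrm{sn}(\Sigma;a,a')$, in general position with respect to the defects. We only use markings that avoid the defect points. They form an equivalent full subcategory of $\mathcal A(Y)$.

Define a $\mathfrak B$-diagram $\mathcal S*\Gamma$ by superimposing the two graphs. In a region labelled $\mathcal M$, replace the labels of $\Gamma$ by their actions on $\mathcal M$. Label a crossing of $P$ with a defect $G$ by the module constraint
$$G(P\triangleright-)\cong P\triangleright G(-)$$
or its inverse, according to the sign of the crossing. By Lemma 3.1(b,c), the rotated crossings are the constraints for $G^*$ and $P^\vee$.

A boundary datum $y$ and a marking $a$ likewise give a $\mathfrak B$-boundary datum $y*a$. By Lemma 3.2, every point on an edge of $\Gamma$ is an anchor. So all these diagrams and data are admissible.

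Put $\mathbb F_y(a)=V(y*a)$, taking the tensor product over components. Define the linear map $\mathrm{Cor}(\mathcal S)(\Gamma):\mathbb F_y(a)\to\mathbb F_{y'}(a')$ by
$$\beta\big(\mathrm{Cor}(\mathcal S)(\Gamma)\,v,\;w\big)=\big\langle\,\mathcal S*\Gamma\text{ closed with the caps }v,w\,\big\rangle.\tag{7}$$
This determines the map because $\beta$ is nondegenerate.

### The map depends only on the string-net

A generic isotopy of $\Gamma$ changes $\mathcal S*\Gamma$ by isotopies and three kinds of moves.

- Two crossings are created or cancelled. The constraint cancels against its inverse.
- A vertex of $\Gamma$ crosses a defect line. The constraint is natural and multiplicative in the object of $\mathcal C$.
- An edge of $\Gamma$ crosses a defect vertex. That vertex is a module transformation.

Each move is therefore a local relation in $\mathfrak B$. A defining relation of $\mathrm{sn}$ can be isotoped into a single region, where it is a local relation by Lemma 3.1(b). All these relations are admissible, because part of an edge of $\Gamma$ lies outside the disc. Hence (7) descends to $\mathrm{sn}(\Sigma;a,a')$.

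Proposition 4.1(a) also gives the following *planar rule*. If capping the incoming boundary turns $\Sigma$ into a disc or half-disc, then $\mathrm{Cor}(\mathcal S)(\Gamma)v$ is its graphical evaluation.

In particular, the product world sheet over $y$ makes $\mathbb F_y$ an $\mathcal A(Y)$-module. A collar attached to $\Sigma$ can be absorbed into the adjacent cap, so (7) is natural in $a,a'$. Thus
$$\mathrm{Cor}(\mathcal S)\in\mathrm{Bl}(\Sigma;\mathbb F_y,\mathbb F_{y'}).$$

### Identification of the fields

On a connected $Y$, every marking is isomorphic to a single point $P$ placed before the defect points. For an interval,
$$\mathbb F_y(P)=\mathrm{Hom}(P\triangleright m,Gn)=\mathrm{Hom}_{\mathcal C}(P,\underline{\mathrm{Hom}}(m,Gn)),$$
as required.

For a circle, $\mathbb F_y(P)=\mathrm{Nat}(P\triangleright-,G)$. A winding strand labelled $R$ sends $\alpha$ to the transformation
$$(R^\vee\otimes P\otimes R)\triangleright m\xrightarrow{\ \alpha_{R\triangleright m}\ }R^\vee\triangleright G(R\triangleright m)\cong(R^\vee\otimes R)\triangleright Gm\xrightarrow{\ \mathrm{ev}\ }Gm.$$

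Let $(X,\sigma)\in Z(\mathcal C)$. By Yoneda's lemma and left exactness, maps $\mathrm{Hom}_{\mathcal C}(P,X)\to\mathbb F_y(P)$ natural in the projective object $P$ correspond to transformations $\alpha:X\triangleright-\Rightarrow G$. Such a map commutes with the winding strands exactly when
$$\alpha_{R\triangleright m}=(R\triangleright\alpha_m)\circ(\sigma_R\triangleright m),$$
with the constraint of $G$ suppressed. If this holds for projective $R$, it holds for all $R$ by naturality. It says that $\alpha$ is a module transformation. Therefore
$$\mathrm{Hom}_{Z(\mathcal C)}(X,\mathbb F_y)=\mathrm{Nat}_{\mathcal C}(X\triangleright-,G),$$
and $\mathbb F_y=\underline{\mathrm{Nat}}(\mathrm{id},G)$.

### The five properties

1. A diffeomorphism $f$ takes $\mathcal S*\Gamma$ to $f\mathcal S*f\Gamma$. Hence $\mathrm{Cor}(f\mathcal S)(f\Gamma)=\mathrm{Cor}(\mathcal S)(\Gamma)$. If $f$ is isotopic to the identity, then $f\Gamma=\Gamma$ as a string-net.

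2. Multiplicativity follows from Proposition 4.1(a). Cutting $(\cup\mathcal S)*(\cup\Gamma)$ along the seam and applying (6) gives exactly the partial trace (4).

3. This holds by the definition of the module structure on $\mathbb F_y$. Two suitably bent cylinders or strips sew to a product, so their correlators are nondegenerate.

4. Push $\Gamma$ off the disc or half-disc and apply Proposition 4.1(a).

5. A block for a pair of pants is a morphism $\mu:E\otimes E'\to E''$. Its value on two parallel strands $P,P'$ is $f\otimes f'\mapsto\mu\circ(f\otimes f')$. Apply the planar rule to this graph.

   For $\alpha:P\triangleright G_2\Rightarrow G_3$ and $\alpha':P'\triangleright G_1\Rightarrow G_2$ on one defect line, it gives $\alpha\circ(P\triangleright\alpha')$. For $\alpha:P\triangleright H\Rightarrow H'$ and $\alpha':P'\triangleright G\Rightarrow G'$ on parallel lines, it gives
$$P\triangleright P'\triangleright HG\cong P\triangleright H(P'\triangleright G)\Rightarrow P\triangleright HG'\Rightarrow H'G'.$$
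   These are the vertical and horizontal compositions. For two boundary fields, the rule gives $f\circ(P\triangleright f')$. For the bulk-to-boundary world sheet, it gives $\alpha\mapsto\alpha_m$. ∎

## 6. Proof of Theorem B

### 6.1 The modular transformation

Let $\mathcal D$ be modular, with braiding $c$ and twist $\theta$. Put $c^2_{X,Y}=c_{Y,X}c_{X,Y}$, and write $c^{-2}_{X,Y}$ for its inverse. Let $K=\int^VV^\vee\otimes V$, with structure maps $\iota_V$. We recall the following facts from [Ly, KL].

The object $K$ is a Hopf algebra with a two-sided integral $\Lambda$. It acts on every object $Y$ from the right by
$$R_Y(\mathrm{id}\otimes\iota_W)=(\mathrm{id}\otimes\mathrm{ev}_W)(c^2_{Y,W^\vee}\otimes\mathrm{id}).$$
Define $\mathsf T\iota_V=\iota_V(\mathrm{id}\otimes\theta_V)$ and $\mathsf S=\Omega(\mathrm{id}_K\otimes\Lambda)$, where
$$\Omega(\iota_V\otimes\iota_W)=(\mathrm{ev}_V\otimes\iota_W)(\mathrm{id}\otimes c^2_{V,W^\vee}\otimes\mathrm{id}).$$
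Normalize $\Lambda$ so that $\mathsf S^2$ is the inverse antipode. Then $(\mathsf{ST})^3=\zeta\,\mathsf S^2$ for a scalar $\zeta$. This normalization fixes $\Lambda$ up to sign, and changing the sign negates $\zeta$. We choose the sign so that $\zeta\ne-1$. Nothing is lost, since a nonzero vector fixed by $\mathsf S$ and $\mathsf T$ forces $\zeta=1$.

Put $\pi_Y=R_Y(\mathrm{id}\otimes\Lambda)$. Since $\Lambda$ is an integral, $K$ acts on $\mathrm{im}\,\pi_Y$ through its counit. This says that $\mathrm{im}\,\pi_Y$ has trivial double braiding with every object. Hence
$$\mathrm{im}\,\pi_Y\text{ is a direct sum of copies of }\mathbf 1.\tag{8}$$

For a natural endomorphism $\xi_{V,X}$ of $V\otimes X$, define $[\xi]_X:K\otimes X\to X$ by
$$[\xi]_X(\iota_V\otimes\mathrm{id})=(\mathrm{ev}_V\otimes\mathrm{id})(\mathrm{id}\otimes\xi_{V,X}).$$
Modularity is equivalent to invertibility of the Drinfeld map [Sh2]. Applied to the reversed braiding, this says that a morphism $f$ into $K$ is determined by the family $[c^{-2}]_X(f\otimes\mathrm{id}_X)$.

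Writing $[\pi]$ for the case $\xi_{V,X}=\pi_{V\otimes X}$, we have
$$[c^{-2}]_X(\mathsf S\otimes\mathrm{id}_X)=[\pi]_X.\tag{9}$$
Indeed, the hexagon identities give
$$R_{V\otimes X}(\mathrm{id}\otimes\iota_W)=(\mathrm{id}_V\otimes\mathrm{ev}_W\otimes\mathrm{id}_X)(c^2_{V,W^\vee}\otimes c^{-2}_{W,X})(\mathrm{id}_V\otimes c_{X,W^\vee\otimes W}).$$
Now insert $\Lambda$ and use $c_{X,K}(\mathrm{id}\otimes\Lambda)=\Lambda\otimes\mathrm{id}$.

### 6.2 Two operators on modules

Let $(F,\mu,\eta,\Delta,\varepsilon)$ be a nonzero commutative symmetric Frobenius algebra in $\mathcal D$. Such an algebra is cocommutative and has $\theta_F=\mathrm{id}$. Define $\Phi:F\to F^\vee$ by $\mathrm{ev}_F(\Phi\otimes\mathrm{id})=\varepsilon\mu$. The torus one-point function is
$$v=\iota_F(\Phi\otimes\mathrm{id})\Delta:F\to K.$$
The algebra is *modular* if $\mathsf Sv=v$. By the main theorem of [FS1], modular Frobenius algebras correspond bijectively to consistent systems of bulk correlators.

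We have $v\neq0$. Indeed, $v\eta$ is the internal character of $F$, characters are additive, and the irreducible characters are linearly independent [Sh1].

For a left $F$-module $(M,\rho)$, put
$$\rho'=\rho\,c^2_{F,M}=\theta_M\,\rho\,(\mathrm{id}\otimes\theta_M^{-1}).$$
This is a second action of $F$. The module is *local* if $\rho'=\rho$.

A simple commutative algebra is *Lagrangian* if every local module is a direct sum of copies of the algebra. By [CSZ, SY1], this is equivalent to $\mathrm{FPdim}(F)^2=\mathrm{FPdim}(\mathcal D)$, the definition used in [SY2].

Put $\kappa=\Delta\eta$ and $\delta=(\mathrm{id}\otimes\rho)(\kappa\otimes\mathrm{id}):M\to F\otimes M$. The map $\delta$ is $F$-linear. Define
$$\Pi_M=\rho\,(\mathrm{id}\otimes\pi_M)\,\delta,\qquad Q_M=\rho'\delta.$$

**Lemma 6.1.**

(a) *$\Pi$ and $Q$ are natural $F$-linear endomorphisms. The image of $\Pi_M$ is a quotient of a sum of copies of $F$. The image of $Q_M$ is local.*

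(b) *For $\lambda\in k$, we have $\mathsf Sv=\lambda v$ if and only if $\Pi=\lambda Q$.*

(c) *If $N$ is local and $X\in\mathcal D$, then $Q_{N\otimes X}=\mathrm{id}_N\otimes_FQ_{F\otimes X}$.*

*Proof.* (a) Naturality is clear. The claims about $\Pi$ follow from (8), since $\Pi_M$ factors through the free module $F\otimes\mathrm{im}\,\pi_M$.

For $Q$, put $B=\rho'(\mathrm{id}\otimes\rho)$ and $B'=\rho(\mathrm{id}\otimes\rho')$. Naturality of the braiding and commutativity of $F$ give
$$B=\rho(\mu c_{F,F}\otimes\mathrm{id})(\mathrm{id}\otimes c^2_{F,M})(c_{F,F}\otimes\mathrm{id})=B'(c_{F,F}\otimes\mathrm{id}).$$
By cocommutativity,
$$Q_M=B(\kappa\otimes\mathrm{id})=B'(\kappa\otimes\mathrm{id}),\qquad B(\Delta\otimes\mathrm{id})=B'(\Delta\otimes\mathrm{id}).$$
The Frobenius relations now give
$$Q_M\rho=B(\Delta\otimes\mathrm{id}),\quad \rho'(\mathrm{id}\otimes Q_M)=B(\Delta\otimes\mathrm{id}),\quad\rho(\mathrm{id}\otimes Q_M)=B'(\Delta\otimes\mathrm{id}).$$
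These three maps are equal. So $Q_M$ is $F$-linear, and $\rho=\rho'$ on its image.

(b) On a free module $F\otimes X$ we have $\delta=\Delta\otimes\mathrm{id}$. Therefore
$$(\varepsilon\otimes\mathrm{id})\Pi_{F\otimes X}=[\pi]_X(v\otimes\mathrm{id}).$$
Since $c^{-2}_{F,X}=(\mathrm{id}\otimes\theta_X)\theta^{-1}_{F\otimes X}$, we also have
$$(\varepsilon\otimes\mathrm{id})Q_{F\otimes X}=\theta_X(\varepsilon\mu\otimes\mathrm{id})(\mathrm{id}\otimes\theta^{-1}_{F\otimes X})(\Delta\otimes\mathrm{id})=[c^{-2}]_X(v\otimes\mathrm{id}).\tag{10}$$
Because $F$ is Frobenius, an $F$-linear map into $F\otimes X$ is determined by its composite with $\varepsilon\otimes\mathrm{id}$. By (9), $\mathsf Sv=\lambda v$ is thus equivalent to $\Pi=\lambda Q$ on free modules. Every module is a quotient of a free one.

(c) Give $N$ the right action $r=\rho c_{N,F}$, which equals $\rho c_{F,N}^{-1}$ by locality. Cocommutativity and naturality of the braiding give $c_{F,N}\delta_N=(r\otimes\mathrm{id})(\mathrm{id}\otimes\kappa)$. Call this map $d$. Expanding $c^2_{F,N\otimes X}$ yields
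$$Q_{N\otimes X}=(r\otimes\mathrm{id})(\mathrm{id}_N\otimes c^2_{F,X})(d\otimes\mathrm{id}).$$
For $N=F$, this reads $Q_{F\otimes X}=(\mu\otimes\mathrm{id})(\mathrm{id}\otimes c^2_{F,X})(\Delta\otimes\mathrm{id})$. Applying $N\otimes_F-$ turns $\mu$ into $r$ and $\Delta$ into $d$. ∎

Since $v\ne0$, equation (10) shows that $Q\ne0$.

### 6.3 The two implications

Now let $F$ be simple. By commutativity, it is also simple as a left module. So every $\mathrm{im}\,\Pi_M$ is a direct sum of copies of $F$.

Note also that $\mathrm{Hom}_F(-,F\otimes I)\cong\mathrm{Hom}_{\mathcal D}(-,I)$. Hence $F\otimes I$ is an injective module whenever $I$ is injective in $\mathcal D$. As projective objects of $\mathcal D$ are injective, so are projective $F$-modules.

**Modular implies Lagrangian.** By Lemma 6.1(b), $Q=\Pi$. Choose $X$ with $Q_{F\otimes X}\neq0$, and factor this map as
$$F\otimes X\twoheadrightarrow F^{\oplus n}\overset{i}{\hookrightarrow}F\otimes X,\qquad n\geq1.$$
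Let $N$ be a local module. We claim that $N\otimes_Fi$ is a monomorphism. Choose an embedding $j:\mathbf 1\to I$ with $I$ injective. Then $(\mathrm{id}_F\otimes j)^{\oplus n}$ factors through $i$. Under $N\otimes_F-$ it becomes the monomorphism $(\mathrm{id}_N\otimes j)^{\oplus n}$, which proves the claim.

Lemma 6.1(c) now gives
$$N^{\oplus n}\cong\mathrm{im}\,Q_{N\otimes X}=\mathrm{im}\,\Pi_{N\otimes X}.$$
The right side is a direct sum of copies of $F$. Hence so is $N$.

**Lagrangian implies modular.** Consider the natural endomorphisms of the identity functor on $F$-modules whose images are all sums of copies of $F$. Both $\Pi$ and $Q$ are of this kind.

Such an endomorphism is determined on the indecomposable projectives. It vanishes on all of them except possibly the projective cover $P_F$ of $F$, where it factors as $P_F\twoheadrightarrow F\to P_F$. Since $P_F$ is indecomposable and injective, its socle is simple. So these endomorphisms form a space of dimension at most one.

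As $Q\ne0$, we get $\Pi=\lambda Q$, and hence $\mathsf Sv=\lambda v$.

On the component $\iota_F$, the antipode braids the two legs and twists one of them. It fixes $v$, because $F$ is symmetric and cocommutative with trivial twist. Thus $\lambda^2=1$. Also $\mathsf Tv=v$, so $(\mathsf{ST})^3=\zeta\mathsf S^2$ gives $\lambda=\zeta$. Since $\zeta\neq-1$, we conclude that $\lambda=1$. ∎

## 7. Classification and examples

Write $Z(\mathcal M)=\underline{\mathrm{Nat}}(\mathrm{id}_{\mathcal M},\mathrm{id}_{\mathcal M})$. This is the adjoint algebra of $\mathcal M$.

**Proof of Corollary C.** Shimizu and Yadav [SY2, Thm. 1] prove that $\mathcal M\mapsto Z(\mathcal M)$ is a bijection from equivalence classes of indecomposable exact module categories to isomorphism classes of Lagrangian algebras in $Z(\mathcal C)$. They also prove that $\mathcal M$ is pivotal whenever $Z(\mathcal M)$ is symmetric Frobenius.

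Conversely, for modular $\mathcal C$ and pivotal $\mathcal M$, the algebra $Z(\mathcal M)$ is symmetric Frobenius [FS2].

By Theorem B, the Lagrangian symmetric Frobenius algebras are exactly the simple modular Frobenius algebras. By Theorem A, $Z(\mathcal M)$ is the bulk algebra of the phase $\mathcal M$. ∎

For these algebras, $\mathrm{Hom}(F,\mathbf 1)\cong\mathrm{Hom}(\mathbf 1,F)=k$. So the Frobenius form is unique up to a scalar.

**Proposition 7.1.** *Let $H$ be a finite-dimensional, non-semisimple, factorizable ribbon Hopf algebra with pivotal element $g$, and let $\mathcal C=\mathrm{Rep}\,H$.*

(a) *The category $\mathcal M=\mathrm{Rep}\langle g\rangle$ is an indecomposable pivotal module category. Its bulk algebra is not that of any special symmetric Frobenius algebra in $\mathcal C$.*

(b) *If $g^2\ne1$, then $Z(\mathcal C)$ contains a modular Frobenius algebra with $\dim\mathrm{Hom}(\mathbf 1,F)=1$ that is not simple.*

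Both parts apply to $u_q(\mathfrak{sl}_2)$ at a root of unity of odd order at least three.

*Proof.* (a) The category $\mathcal C$ acts by restriction and tensor product. The module category $\mathcal M$ is semisimple, hence exact. It is indecomposable because $H$ is free over $k\langle g\rangle$. The left partial trace inserts $g^{-1}$, so $t_q(f)=\mathrm{tr}(g^{-1}f)$ is a nondegenerate trace satisfying (1).

Suppose that $\mathcal M\simeq\mathcal C_A$ with $A$ separable. Every $A$-bimodule is then a summand of some $A\otimes X\otimes A$. The functor
$$\mathrm{Hom}_{A|A}(A\otimes X\otimes A,-)=\mathrm{Hom}_A(X\otimes A,-)$$
is exact, because $\mathcal C_A$ is semisimple. So ${}_A\mathcal C_A$ is a fusion category. Its Morita dual $\mathcal C$ is then semisimple [ENO, §2], a contradiction.

A special Frobenius algebra $A$ is separable, and its bulk algebra is $Z(\mathcal C_A)$ [Wo, Prop. 8.3]. If this bulk algebra is simple, then $\mathcal C_A$ is indecomposable. The claim now follows from the injectivity in Corollary C.

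(b) Let $F=Z(\mathcal M)$. Choose a character $\chi$ of $\langle g\rangle$ with $\chi(g)^2\ne1$. Conjugation by the module autoequivalence $G=-\otimes\chi$ is an algebra automorphism $\phi$ of $F$ of finite order.

By (5), the two orientations of a contractible $G$-loop have values $d=\chi(g)^{-1}$ and $d^{-1}$. By the planar rule, the cylinder encircled by a $G$-loop has correlator $d\,\phi$. Sew a disc onto its outgoing end and shrink the loop there, where it has value $d^{-1}$. The disc correlator $\varepsilon'$ therefore satisfies
$$\varepsilon'\phi=\nu\,\varepsilon',\qquad\nu=d^{-2}\ne1.$$
We have $\varepsilon'\ne0$, since a disc and a pair of pants sew to a cylinder. The block space of the disc is naturally $\mathrm{Hom}(F,\mathbf 1)=k\varepsilon$. Hence $\varepsilon\phi=\nu\varepsilon$.

Decompose $F=\bigoplus_\lambda F_\lambda$ into eigenobjects of $\phi$. The unit lies in $F_1$, and $\varepsilon$ is supported on $F_\nu$. Put $w(1)=0$, $w(\nu)=2$, and $w(\lambda)=1$ otherwise. For $s\in k$, define
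$$\mu_s=s^{\,w(\lambda)+w(\lambda')-w(\lambda\lambda')}\,\mu\qquad\text{on }F_\lambda\otimes F_{\lambda'}.$$
The exponents are nonnegative, and they vanish when $\lambda\lambda'=\nu$. So $\varepsilon\mu_s=\varepsilon\mu$. We obtain a family of commutative symmetric Frobenius algebras whose structure maps are polynomial in $s$.

For $s\ne0$, the algebra is isomorphic to $F$ with a rescaled counit. Rescaling does not change $v$, so these algebras are modular. The polynomial identity $\mathsf Sv_s=v_s$ therefore also holds at $s=0$.

At $s=0$, the subobject $F_\nu$ is a nonzero proper ideal. The underlying object has not changed, so $\mathrm{Hom}(\mathbf 1,F)$ is still one-dimensional. ∎

In a semisimple category this cannot happen. The counit is nonzero on any nonzero ideal, so the ideal contains a copy of $\mathbf 1$. If the vacuum is unique, the ideal then contains the unit. Thus Theorem B and Corollary C recover the classification of [KR].
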